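\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tabularx}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sh}{\mathcal{S}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\co}{co}

\begin{document}

\title{The Picard Group of a Double Affine Hecke Algebra}
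\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\HH=\HH_{q,t}(R)$ be the double affine Hecke algebra of a reduced irreducible root system, where $q$ is not a root of unity and $t_\alpha^2\notin q_\alpha^{\Z}$. We prove that every Morita equivalence between $\HH$ and another such algebra is a shift functor composed with explicit isomorphisms. It follows that $\Pic(\HH)=\Out(\HH)$, and that this group is generated by Cherednik's $\SL_2(\Z)$, the diagram automorphisms and a finite group of characters. We classify these algebras up to isomorphism. We also classify them up to Morita equivalence, for generic parameters in every type and for all the above parameters in type $A$.
\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a reduced irreducible root system, and let $\HH=\HH_{q,t}(R)$ be its double affine Hecke algebra (DAHA) over $\C$. It depends on $q\in\C^*$ and on a number $t_\alpha\in\C^*$ for each root length. Put $q_\alpha=q^{(\alpha,\alpha)/2}$, short roots having square length $2$. Our standing assumptions are
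\begin{gather}
q\ \text{ is not a root of unity},\label{A1}\\
t_\alpha^2\notin q_\alpha^{\Z}\quad\text{for all }\alpha\in R .\label{A2}
\end{gather}
In this setting we $(a)$ describe the invertible bimodules between $\HH$ and any other DAHA, $(b)$ compute $\Pic(\HH)$ and $\Out(\HH)$, and $(c)$ study when two DAHA are isomorphic or Morita equivalent. The answer to $(b)$ is
\[
\Pic(\HH)=\Out(\HH)\cong (Z\times Z)\rtimes\frac{\SL_2(\Z)\times\Sigma}{\langle(-1,-w_0)\rangle}\ ,
\]
where $Z$ is the centre of the simply connected group of type $R$ and $\Sigma$ is the symmetry group of the Dynkin diagram.

These questions have three sources. First, the quantum torus $A_q=\C\langle x^{\pm1},y^{\pm1}\rangle/(xy-qyx)$ is the DAHA of $\GL_1$. Berest, Ramadoss and Tang \cite{BRT} proved that $\Pic(A_q)\cong(\C^*/q^{\Z})^2\rtimes\SL_2(\Z)$, and they matched the action of this group on ideals with Cherednik's modular action on a DAHA. Their argument uses the Calogero--Moser classification of ideals and the fact that $A_q$ is hereditary and generated by units which commute up to scalars. None of this is available for a general DAHA.

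Second, the modular group action is the main symmetry of the theory: it contains the difference Fourier transform of Macdonald theory \cite{C}. It was constructed by Cherednik and studied for all affine types by Ion and Sahi \cite{IS}; see also Oblomkov \cite{O} for rank one. We know of no earlier result in higher rank showing that the known symmetries are the only ones. Theorem~\ref{Pic} shows this for automorphisms, and even for Morita self-equivalences.

Third, Berest, Etingof and Ginzburg \cite{BEG} classified the \emph{rational} Cherednik algebras of the symmetric group up to isomorphism and Morita equivalence, for transcendental values of the parameter. They used traces on $K_0$, which obstruct equivalences but do not list them. Theorem~\ref{Main} lists all equivalences, in all types. It also covers singular values such as $t=q^{1/3}$ in type $A_2$. At these values the Morita classification depends on a sign (Theorem~\ref{TypeA}).

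Our method is to show that the skew field underlying $\HH$ has very few valuations. A Morita equivalence must permute those which are bounded on an infinite-dimensional subspace of $\HH$. Each of these has a slope in $\mathbb P^1(\Q)$, which the modular group can move to $\infty$. The equivalence then respects the realization of $\HH$ by difference-reflection operators, and it can be read off from zeros and poles. Valuations were applied to quantum tori in \cite{AD,BG}, and to automorphisms of $\SL_2$-character varieties by March\'e and Simon \cite{MS}; we take the general strategy from these works. Shift functors are well known in the rational case \cite{BEG,GS}. Lemma~\ref{inter} is a form of the residue construction of \cite{GKV}, and the alcove criterion of Lemma~\ref{crit} is modelled on \cite{We,L}.

We do not treat parameters violating \eqref{A2}, the system $C^\vee C_n$, or reductive root data such as $\GL_n$. Outside type $A$, for multiplicatively dependent parameters, we reduce Morita equivalence to the invertibility of one explicit bimodule, but for this we prove only a sufficient condition.

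Section~\ref{S2} introduces the standard isomorphisms and shift bimodules and states the main theorem. The Picard group is computed in Section~\ref{S3}, and the classification results are in Section~\ref{S4}. Section~\ref{S5} contains the proof of the main theorem. An appendix compares the answers with those for $A_q$. All algebras, isomorphisms and bimodules are $\C$-linear.

\section{Invertible Bimodules of $\HH$}\label{S2}

\subsection{The algebra}
Let $V$ be the Euclidean space spanned by $R$, let $W$ be the Weyl group, and let $\Lambda\supset\Lambda_0$ be the weight and root lattices. Write $\rho$ for the half-sum of positive roots and $d_\alpha=(\alpha,\alpha)/2$. Fix a logarithm of $q$, so that its rational powers are defined. The algebras below depend only on $q^{1/m}$, where $\frac1m\Z$ is the group generated by $(\Lambda,\Lambda)$.

Let $B=\C[x^\lambda:\lambda\in\Lambda]$ be the coordinate ring of the torus $\T=\Hom(\Lambda,\C^*)$, and let $K$ be its fraction field. The group $G=\Lambda\rtimes W$, whose translations we write as $y^\mu$, acts on $V$. It acts faithfully on $K$ by
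\[
y^\mu w\,(x^\lambda)=q^{-(w\lambda,\mu)}\,x^{w\lambda}.
\]
By \eqref{A1}, the translations $y^\mu$ with $\mu$ in a sublattice of finite index, or in a nonempty open cone, are Zariski dense in $\T$. In particular, every prime divisor of $\T$ has an infinite orbit. Put $\D=K\rtimes G$. For $h=\sum f_g\,g\in\D$, the \emph{support} of $h$ is $\{g:f_g\neq0\}$, and $\co(h):=f_1$.

The affine roots are the functions $a=\alpha+jd_\alpha$ on $V$, with $\alpha\in R$ and $j\in\Z$. We call $\alpha$ the gradient of $a$, and put $x^a=q_\alpha^jx^\alpha$ and $t_a=t_\alpha$. Let $\Phi$ be the set of affine roots and $\Phi_+$ the subset of those positive on the fundamental alcove. The simple roots are $a_1,\dots,a_n\in R$ and $a_0=1-\vartheta$, where $\vartheta$ is the highest short root. The reflections $s_i=s_{a_i}$ generate the affine Weyl group $W_{\rm aff}$, and $G=\Pi\ltimes W_{\rm aff}$ with $\Pi\cong\Lambda/\Lambda_0$. Put $I(g)=\Phi_+\setminus g\Phi_+$.

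Under \eqref{A1}, the DAHA is the subalgebra $\HH\subset\D$ generated by $B$, $\Pi$ and
\[
T_i=t_{a_i}+\frac{1-t_{a_i}x^{a_i}}{1-x^{a_i}}\,(s_i-1),\qquad 0\le i\le n .
\]
We use the PBW theorem (\cite[\S3.2]{C}, \cite[Ch.~4]{M}). The products $T_g=\pi T_{i_1}\cdots T_{i_l}$, taken along reduced expressions of $g\in G$, form a basis of $\HH$ as a left and as a right $B$-module, and
\begin{equation}\label{PBW}
T_g\in c_g\,g+\sum_{g'<g}Kg',\qquad c_g=\prod_{a\in I(g)}\frac{1-t_ax^a}{1-x^a}\ ,
\end{equation}
where $<$ is the Bruhat order. Thus $\D=K\HH=\HH K$ and $\HH\cap K=B$. Moreover,
\begin{equation}\label{lead}
\text{if $g$ has maximal length in the support of $h\in\HH$, then $f_g\in Bc_g$.}
\end{equation}
By specialization this also holds for $t=0$; we denote that algebra by $\N$. It contains $G$ and every $\HH_{q,t}$, and it preserves $B\subset K$. The coefficients of its elements have poles only along the hypersurfaces $x^a=1$.

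The intertwiners $\psi_g=\prod_{a\in I(g)}(1-t_ax^a)\cdot g$ lie in $\HH$, as one checks for $g=s_i$. For $f\in B$,
\begin{equation}\label{psi}
\psi_g\,f\,\psi_{g^{-1}}=n_g\,g(f),\qquad n_g=\prod_{a\in I(g)}(1-t_ax^a)(1-t_ax^{-a}).
\end{equation}
Two hypersurfaces $x^\alpha=c$ and $x^\beta=c'$ have a common component only if $\beta=\pm\alpha$ and they coincide. So \eqref{A2} implies that
\begin{equation}\label{cop}
\text{the functions $1-t_ax^a$ are pairwise coprime, and prime to every $1-x^{a'}$.}
\end{equation}

\subsection{Standard isomorphisms}
Let $Z=\Hom(\Lambda/\Lambda_0,\C^*)$. A pair $(\chi,\chi')\in Z\times Z$ multiplies $x^\lambda y^\mu w$ by $\chi(\lambda)\chi'(\mu)$; this is an automorphism of $\D$ preserving $\HH$. The group $\Sigma$ of diagram automorphisms of $R$ acts on $\D$ and $\HH$ as well. It contains $\varsigma=-w_0$. The automorphism $\tau$ of $\D$ which fixes $K$ and $W$ and satisfies
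\[
\tau(y^\mu)=q^{-(\mu,\mu)/2}\,x^\mu y^\mu
\]
has $\tau(s_0)=x^{-a_0}s_0$, and it preserves $\HH$.

Let $Y_\mu\in\HH$ be Cherednik's commuting elements; for dominant $\mu$, $Y_\mu$ is a scalar multiple of $T_{y^\mu}$. By \cite[\S3.2]{C}, there is an automorphism $\varphi$ of $\HH$ which fixes $T_1,\dots,T_n$ and satisfies
\begin{equation}\label{four}
\varphi(x^\lambda)=Y_\lambda^{-1},\qquad \varphi^2(h)=T_{w_0}^{-1}\,\varsigma(h)\,T_{w_0},\qquad(\varphi\tau^{-1})^3=\varphi^2 .
\end{equation}
(There $\tau$ and $\varphi$ are called $\tau_+$ and $\sigma$.) Hence there is a homomorphism $\SL_2(\Z)\to\Out(\HH)$ with
\[
\begin{pmatrix}1&1\\0&1\end{pmatrix}\mapsto\tau,\qquad
\begin{pmatrix}0&1\\-1&0\end{pmatrix}\mapsto\varphi,\qquad -1\mapsto\varsigma .
\]
The \emph{standard automorphisms} are those generated by $Z\times Z$, $\Sigma$, $\tau$ and $\varphi$.

There are two ways to invert parameters. The map $x^\lambda\mapsto x^{-\lambda}$, $g\mapsto g$ gives
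\begin{equation}\label{inv1}
\HH_{q,t}\cong\HH_{q^{-1},t^{-1}} .
\end{equation}
For the second, let $\Psi\subset\Phi$ differ from $\Phi_+$ by a finite set, and introduce the formal product $\Gamma_\Psi=\prod_{a\in\Psi}(1-t_ax^a)$. The ratio of two such products lies in $K^*$. So the rule $\Gamma_{\Psi'}\,fg\,\Gamma_\Psi^{-1}=f\,(\Gamma_{\Psi'}/\Gamma_{g\Psi})\,g$ defines an element of $\D$. Write $\Gamma=\Gamma_{\Phi_+}$. For a simple root $a$, with $t=t_a$,
\[
\Gamma^{-1}\,\frac{1-tx^a}{1-x^a}(s_a-1)\,\Gamma\ \in\ -tx^{-a}\,\frac{1-t^{-1}x^a}{1-x^a}(s_a-1)+B .
\]
Therefore
\begin{equation}\label{inv2}
\Gamma^{-1}\,\HH_{q,t}\,\Gamma=\HH_{q,t^{-1}} .
\end{equation}
Keeping in $\Gamma$ only the roots of one length inverts $t_\alpha$ for that length alone. A \emph{standard isomorphism} is a composite of these inversions, standard automorphisms, and isomorphisms of based root systems.

\subsection{Shift bimodules}

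\begin{lemma}\label{inter}
$\HH=\N\cap\Gamma\N\Gamma^{-1}$.
\end{lemma}
\begin{proof}
The inclusion $\subset$ follows from \eqref{inv2}. Let $h$ lie in the intersection, and let $g$ have maximal length in its support. By \eqref{lead} for $\N$, the function $f=f_g\prod_{a\in I(g)}(1-x^a)$ lies in $B$. Applied to $\Gamma^{-1}h\Gamma$, the same fact gives
\[
f\prod_{a\in I(g)}\frac{1-t_ax^{-a}}{1-t_ax^a}\in B .
\]
By \eqref{cop}, $f_g\in Bc_g$. Subtract an element of $BT_g$ and use induction.
\end{proof}

Let $k=(k_\alpha)$ consist of an integer for each root length. Write $tq^k$ for the parameter $(t_\alpha q_\alpha^{k_\alpha})$, which again satisfies \eqref{A2}, and put $\HH'=\HH_{q,tq^k}$. The product $\Gamma'$ attached to $\HH'$ equals $\Gamma_\Psi$, where
\[
\Psi=\{a+k_\alpha d_\alpha\ :\ a\in\Phi_+\}.
\]
The \emph{shift bimodules} are
\[
\Sh_k=\N\cap\Gamma'\N\Gamma^{-1},\qquad \Sh_k^*=\N\cap\Gamma\N\Gamma'^{-1}.
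\]
By Lemma~\ref{inter}, $\Sh_k$ is an $\HH'$-$\HH$-bimodule, $\Sh_k^*$ is an $\HH$-$\HH'$-bimodule, $\Sh_k\Sh_k^*\subset\HH'$ and $\Sh_k^*\Sh_k\subset\HH$. Also $\Sh_0=\HH$. For each $g\in G$ we have the elements
\begin{equation}\label{pg}
p_g=\prod_{a\in\Psi\setminus g\Phi_+}(1-t_ax^a)\cdot g\ \in\Sh_k,\qquad
p_g^*=g^{-1}\prod_{a\in g\Phi_+\setminus\Psi}(1-t_ax^a)\ \in\Sh_k^*.
\end{equation}

\begin{lemma}\label{uniq}
Let $M\subset\D$ be an $\HH'$-$\HH$-subbimodule and $M^*\subset\D$ an $\HH$-$\HH'$-subbimodule, both meeting $B\setminus\{0\}$. If $MM^*=\HH'$ and $M^*M=\HH$, then $M=\Sh_k$ and $M^*=\Sh_k^*$.
\end{lemma}
\begin{proof}
Choose $0\neq b_1\in M^*\cap B$ and put $b=p_1b_1$. Then $bM\subset p_1\HH\subset\Sh_k$. Let $p\in M$. By \eqref{psi} for $\HH'$, we have $n'_g\,g(b)\,p\in\Sh_k$ for all $g$.

Let $D$ be a prime divisor. By \eqref{cop}, at most one function $1-t'_ax^a$ vanishes on $D$. For $\mu$ in a suitable half-space, neither $a$ nor $-a$ lies in $I(y^\mu)$. By Zariski density, one such $\mu$ also has $y^\mu(b)|_D\ne0$. Thus the ideal $\{f\in B: fp\in\Sh_k\}$ lies in no prime of height one. Since $\Sh_k$ is the intersection of two free left $B$-modules spanning $\D$, we get $p\in\Sh_k$.

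So $M\subset\Sh_k$, and likewise $M^*\subset\Sh_k^*$. Then $\Sh_k=\Sh_kM^*M\subset\HH'M=M$, and likewise $\Sh_k^*\subset M^*$.
\end{proof}

We can now state the main theorem. Its proof occupies Section~\ref{S5}.

\begin{theorem}\label{Main}
Let $\HH=\HH_{q,t}(R)$ satisfy \eqref{A1} and \eqref{A2}. Let $\HH'=\HH_{q',t'}(R')$, where $q'$ is not a root of unity and $t'$ is arbitrary. Let $M$ be an invertible $\HH'$-$\HH$-bimodule. After twisting the right action by a standard automorphism and the left action by a standard isomorphism, we have
\[
\HH'=\HH_{q,tq^k}(R),\qquad M\cong\Sh_k,\qquad \Sh_k\Sh_k^*=\HH',\qquad\Sh_k^*\Sh_k=\HH
\]
for some $k$. If $\HH'=\HH$, then standard automorphisms suffice on both sides, and $k=0$.
\end{theorem}

\section{The Picard Group of $\HH$}\label{S3}

The group $Z\times Z$ consists of the characters of a $(\Lambda/\Lambda_0)^2$-grading of $\HH$. The automorphisms $\tau$, $\varphi$ and those in $\Sigma$ transform this grading linearly, and $\Sigma$ commutes with $\tau$ and $\varphi$. So we have homomorphisms
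\begin{equation}\label{maps}
(Z\times Z)\rtimes\frac{\SL_2(\Z)\times\Sigma}{\langle(-1,\varsigma)\rangle}\ \longrightarrow\ \Out(\HH)\ \longrightarrow\ \Pic(\HH).
\end{equation}
The second one is injective for any algebra \cite{F}.

\begin{theorem}\label{Pic}
Both maps in \eqref{maps} are isomorphisms.
\end{theorem}
\begin{proof}
The composite is onto by Theorem~\ref{Main}, because $\Sh_0=\HH$. Suppose that an automorphism $\sigma$ representing $(\chi,\chi')\cdot\gamma\cdot\delta$ is inner, where $\gamma\in\SL_2(\Z)$ and $\delta\in\Sigma$. Inner automorphisms, $Z\times Z$ and $\Sigma$ all fix the valuation $(0,\rho)$ of Section~\ref{S5}. Hence so does $\gamma$, and Proposition~\ref{slope}(2) gives $\gamma=\pm\tau^j$. Changing $\delta$ if necessary, we may take $\sigma=(\chi,\chi')\,\tau^j\delta$.

This automorphism preserves $K$, so it is conjugation by a unit of $\HH$ of the form $fg$, with $f\in K^*$ and $g\in G$. Compare the two actions on $B$. Since $\Sigma\cap W=1$, and no nontrivial $y^\mu$ has finite order on $\T$, we get $\delta=1$, $g=1$ and $\chi=1$. Now $f$ is a unit of $B$ which commutes with $W$, so it is a constant. Thus $\sigma$ is the identity, whence $j=0$ and $\chi'=1$.
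\end{proof}

For example, $\Pic(\HH)$ is $(\Z/n)^2\rtimes\SL_2(\Z)$ in type $A_{n-1}$ with $n\ge3$. It is $(\Z/2)^2\rtimes\PSL_2(\Z)$ in type $A_1$, and $\PSL_2(\Z)$ in types $E_8$, $F_4$, $G_2$.

\begin{remark}
If no root lies in $2\Lambda$, then $Z$ is the group of $W$-fixed points of $\T/q^\Lambda$. So the factor $Z\times Z$ is the counterpart of the factor $(\C^*/q^\Z)^2$ found in \cite{BRT}, where $W$ is trivial.
\end{remark}

For $z\in\T$, put $\Phi_z=\{a\in\Phi: t_ax^a(z)=1\}$. Given a homomorphism $\ell:\C^*\to\R$ with $\ell(q)=1$, define $\xi_z\in V$ by $(\lambda,\xi_z)=\ell(x^\lambda(z))$. Then
\begin{equation}\label{xi}
a(\xi_z)=-\ell(t_a)\qquad\text{for }a\in\Phi_z .
\end{equation}
We call the parameters \emph{generic} if $q$ and the one or two numbers $t_\alpha$ are multiplicatively independent. In that case the values $\ell(t_\alpha)$ can be prescribed at will.

\begin{corollary}
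Suppose that the parameters are generic, and let $e$ be the symmetrizing idempotent of the finite Hecke algebra. Then $\Pic(e\HH e)=\Out(e\HH e)$, and this is the group of Theorem~\ref{Pic}.
\end{corollary}
\begin{proof}
The standard automorphisms fix $e$, so it is enough to show that $\HH$ is simple. Let $J\neq0$ be an ideal. An element of $J$ with minimal nonempty support lies in some $Kg$. Multiplying it by $\psi_{g^{-1}}$, we see that $J\cap B\neq0$.

Suppose that $J\cap B$ vanishes at $z$. By \eqref{psi}, it vanishes at $y^{-\mu}z$ whenever $n_{y^\mu}(z)\ne0$. Take $\ell(t_\alpha)=0$, so that all $a\in\Phi_z$ vanish at $\xi_z$. Then $n_{y^\mu}(z)\ne0$ for all $\mu$ in the open cone spanned by the translate of the fundamental alcove by $-\xi_z$. Zariski density gives $J\cap B=0$, a contradiction. So $J=\HH$.
\end{proof}

\section{Morita Classification}\label{S4}

In this section $\HH$ and $\HH'$ are as in Theorem~\ref{Main}. We begin with isomorphisms.

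\begin{theorem}\label{Iso}
The algebras $\HH$ and $\HH'$ are isomorphic if and only if $R'\cong R$, $q'^{1/m}=q^{\pm1/m}$, and $t'_\alpha=t_\alpha^{\pm1}$ for each root length. The signs may be chosen independently.
\end{theorem}
\begin{proof}
The standard isomorphisms give sufficiency. For necessity, by Theorem~\ref{Main}, we must show that $k=0$ if $\Sh_k$ is invertible and $\Sh_k=u\HH$ for some $u$. In that case $1\in\Sh_k\Sh_k^*=u\Sh_k^*$, so $u$ is a unit of $\D$ and $u^{-1}\in\Sh_k^*$. Put $\Delta=\Gamma'/\Gamma\in K^*$. Then both $u$ and $\Gamma^{-1}(\Delta^{-1}u)\Gamma$ are units of $\N$.

Fix a root length. Let $\mathcal X$ be the set of components of the hypersurfaces $t_ax^a=1$, for $a$ of that length, and put $\omega(f)=\sum_{D\in\mathcal X}\ord_Df$. This is a $G$-invariant homomorphism $K^*\to\Z$. Order $\Lambda$ totally, and extend $\omega$ to the quotient skew field of $K\rtimes\Lambda$ by taking leading coefficients. As $\D$ is free over $K\rtimes\Lambda$ with basis $W$, the Dieudonn\'e determinant gives a homomorphism $\tilde\omega:\D^*\to\Z$. It equals $|W|\,\omega$ on $K^*$. It is invariant under conjugation by $\Gamma$, because $\omega(\Gamma_{g\Phi_+}/\Gamma)=0$ for all $g$.

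Let $\mathcal O\subset K$ consist of the functions with no pole in $\mathcal X$. By \eqref{cop}, $\N\subset\mathcal O\rtimes G$. The ring $\mathcal O$ is a localization of $B$, so it is regular with $K_0=\Z$. For a regular Noetherian ring $C$ with $K_0(C)=\Z$, a skew Laurent extension $C[y^{\pm1};\gamma]$ has the same properties, and its $K_1$ is generated by $K_1(C)$ and $y$ (see \cite{FH}). By induction, $K_1(\mathcal O\rtimes\Lambda)$ is generated by $K_1(\mathcal O)$ and the $y^\mu$. Hence $\tilde\omega$ vanishes on the units of $\N$, and so $\omega(\Delta)=0$. But $\omega(\Delta)$ is a nonzero multiple of $k_\alpha$.
\end{proof}

For Morita equivalence we need to know when $\Sh_k$ is invertible.

\begin{lemma}\label{crit}
Consider the following condition on $z\in\T$:
\begin{equation}\label{match}
\Phi_z\cap\Psi=\Phi_z\cap g\Phi_+\quad\text{for some }g\in G .
\end{equation}
If it holds for all $z$, then $1\in\Sh_k\Sh_k^*$. Conversely, if $1\in\Sh_k\Sh_k^*$, then it holds for every $z$ such that $x^a(z)\neq1$ for all $a\in\Phi$.
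\end{lemma}
\begin{proof}
By \eqref{pg}, $p_gp_g^*$ is the product of the $1-t_ax^a$ over the symmetric difference of $\Psi$ and $g\Phi_+$. If \eqref{match} always holds, these functions have no common zero, so they generate the unit ideal of $B$.

For the converse, write $p=\sum f_g\,g\in\Sh_k$ and $p^*=\sum g^{-1}f_g^*\in\Sh_k^*$. The functions
\[
f_g,\qquad f_g\,\Gamma_{g\Phi_+}/\Gamma_\Psi,\qquad f_g^*,\qquad f_g^*\,\Gamma_\Psi/\Gamma_{g\Phi_+}
\]
are regular at $z$. By \eqref{cop}, $f_g(z)=0$ if $\Phi_z$ meets $\Psi\setminus g\Phi_+$, and $f_g^*(z)=0$ if $\Phi_z$ meets $g\Phi_+\setminus\Psi$. So if \eqref{match} fails, then $\co(pp^*)=\sum f_gf_g^*$ vanishes at $z$.
\end{proof}

Let $\eta_0$ be a general point of the fundamental alcove. Then $a\in\Psi$ if and only if $a(\eta_0)>k_\alpha d_\alpha$. Thus \eqref{match} holds as soon as there is a point $\eta\in V$ such that
\begin{equation}\label{sign}
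a(\eta)\ \text{ has the sign of }\ a(\eta_0)-k_\alpha d_\alpha\qquad\text{for all }a\in\Phi_z .
\end{equation}

\begin{theorem}\label{Mor}
If $\HH$ and $\HH'$ are Morita equivalent, then $R'\cong R$, $q'^{1/m}=q^{\pm1/m}$, and
\[
t'_\alpha=(t_\alpha q_\alpha^{k_\alpha})^{\pm1},\qquad k_\alpha\in\Z,
\]
for each root length. These conditions are sufficient if the parameters of $\HH$ are generic. More generally, they are sufficient if there are a homomorphism $\ell:\C^*\to\R$ with $\ell(q)=1$ and a number $s>0$ such that $\ell(t_\alpha)=s\,\ell(t_\alpha q_\alpha^{k_\alpha})$ for all $\alpha$.
\end{theorem}
\begin{proof}
Necessity follows from Theorem~\ref{Main}. Given $\ell$, $s$ and $z$, put $\eta=\xi_z+s(\eta_0-\xi_z)$. By \eqref{xi}, $a(\eta)=s\,(a(\eta_0)-k_\alpha d_\alpha)$ for $a\in\Phi_z$. So \eqref{sign} holds, and $1\in\Sh_k\Sh_k^*$. The hypothesis is symmetric in $t$ and $tq^k$, so also $1\in\Sh_k^*\Sh_k$. For generic parameters, take $\ell(t_\alpha)=k_\alpha d_\alpha$ and $s=1/2$.
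\end{proof}

In type $A$ we can decide every case. By \eqref{inv1} we may assume that $q'=q$.

\begin{theorem}\label{TypeA}
Let $R=A_{n-1}$, and let $r$ be the order of $t$ in $\C^*/q^\Z$, so that $3\le r\le\infty$. If $r$ is finite, define $\kappa\in\frac1r\Z$ by $t^r=q^{r\kappa}$. Then $\HH_{q,t}$ and $\HH_{q,t'}$ are Morita equivalent if and only if $t'=(tq^k)^{\pm1}$ for an integer $k$ such that
\[
r>n\qquad\text{or}\qquad \operatorname{sgn}(\kappa+k)=\operatorname{sgn}(\kappa).
\]
\end{theorem}
\begin{proof}
By Theorem~\ref{Main}, we must determine when $\Sh_k$ and $\Sh_k^*$ are mutually inverse. Write points of $\T$ as $(z_1,\dots,z_n)$ with $\prod z_i=1$. An affine root with gradient $\varepsilon_i-\varepsilon_j$ can lie in $\Phi_z$ only if $z_j\in tz_iq^\Z$.

Suppose $r>n$. The classes of the $z_i$ in $\C^*/q^\Z$ then contain no full orbit of $t$. So there is $\eta_1\in V$ with $(\alpha,\eta_1)=1$ for the gradients $\alpha$ of all $a\in\Phi_z$, and $\eta=\eta_0-k\eta_1$ satisfies \eqref{sign}. The same holds with $t$ and $tq^k$ interchanged. If $r$ is finite and the signs agree, then either $k=0$ or Theorem~\ref{Mor} applies.

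Suppose finally that $r\le n$ and the signs differ. By symmetry we may assume $\kappa+k\neq0$. Take $z$ general subject to $z_j=t^{j-1}z_1$ for $j\le r$. No $x^a$ equals $1$ at $z$, and $\Phi_z$ consists of $r$ affine roots $b_1,\dots,b_r$. Their only affine-linear relation is $\sum b_j=-r\kappa$. Hence $\Phi_z\subset g\Phi_+$ for some $g$ if and only if $\kappa<0$, and $\Phi_z\cap g\Phi_+=\emptyset$ for some $g$ if and only if $\kappa>0$. The same is true with $\Psi$ and $\kappa+k$ in place of $\Phi_+$ and $\kappa$. So there is $g_0$ such that $\Phi_z\cap g_0\Psi$ is not of the form $\Phi_z\cap g\Phi_+$. Then \eqref{match} fails at $g_0^{-1}z$, and Lemma~\ref{crit} applies.
\end{proof}

For instance, when $n\geq3$, the DAHA with $t=q^{1/3}$ is Morita equivalent, but not isomorphic, to the one with $t=q^{4/3}$. It is not Morita equivalent to the one with $t=q^{2/3}$.

\section{Valuations and the Proof of Theorem~\ref{Main}}\label{S5}

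Subsections \ref{S51}--\ref{S53} use \eqref{A1} but not \eqref{A2}, so they apply to $\HH'$ as well as to $\HH$. Primes denote objects attached to $\HH'$.

\subsection{Valuations}\label{S51}
The monomials $x^\lambda y^\mu$ span a quantum torus $A\subset\D$. By \eqref{A1}, it is a simple Noetherian domain. Let $F$ be its quotient skew field, and put $E=F^W$ and $Q=F\rtimes W$. The Artinian ring $Q$ is the quotient ring of the simple ring $\D$. So it is simple, and it is also the quotient ring of $\HH$. For $\epsilon=|W|^{-1}\sum w$ we have $\epsilon Q\epsilon=E\epsilon$ and $Q\epsilon\cong F$. Thus $Q$ is a matrix algebra over $E$, and $F$ is finite-dimensional over $E$.

A \emph{valuation} is a homomorphism $v:E^*\to\Q$ with nonzero discrete image, such that $v(\C^*)=0$ and $v(e+e')\le\max\{v(e),v(e')\}$. On a matrix algebra over $E$ it defines a \emph{gauge} $\|h\|=\max v(h_{ij})$. Another choice of matrix units changes the gauge by a bounded amount. In particular, the notion of a \emph{bounded set}, one on which the gauge is bounded above, depends only on $v$.

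A nonzero pair $\nu=(\xi,\eta)\in(\Lambda\otimes\Q)^2$ defines a degree function on $A$, and hence on $F$:
\[
\nu\Big(\sum c_{\lambda\mu}x^\lambda y^\mu\Big)=\max_{c_{\lambda\mu}\neq0}\big((\lambda,\xi)+(\mu,\eta)\big).
\]
We write $\deg_\xi$ for its restriction to $K$. Its restriction to $E$ is a valuation. The function $\|\sum f_ww\|_\nu=\max_{w,w'}(w'\nu)(f_w)$ on $Q$ is ultrametric and submultiplicative, and it agrees with $\nu$ on $E\epsilon$. Multiplying by matrix units, we see that it differs from the gauge of $\nu|_E$ by a bounded amount. On $\D$ it is given by
\begin{equation}\label{gauge}
\Big\|\sum f_g\,g\Big\|_\nu=\max_{g\in G,\ w\in W}\big(\deg_{w\xi}f_g+(g(0),w\eta)\big).
\end{equation}
The growth of the gauge on powers of monomials is the support function of the convex hull of $W\nu$. So $\nu|_E$ determines the orbit $W\nu$.

\begin{proposition}\label{val}
Every valuation $v$ of $E$ has the form $\nu|_E$.
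\end{proposition}
\begin{proof}
Let $\hat E$ be the completion. The $F$-$\hat E$-bimodule $F\otimes_E\hat E$ is finite-dimensional over $\hat E$ and is generated by $1\otimes1$. Let $U$ be a simple quotient, and let $u_0\ne0$ be the image of $1\otimes1$. Then $eu_0=u_0e$ for $e\in E$. A nonzero element of $A$ acts bijectively on any $A$-stable $\hat E$-subspace of $U$, so the only such subspaces are $0$ and $U$. Norm $U$ by the largest valuation of a coordinate in a fixed basis.

Let $X$ be a monomial. We claim that there is $r\in\Q$ with
\begin{equation}\label{iso}
\|X^ju\|=\|u\|+jr+O(1),\quad\text{uniformly in }j\in\Z\text{ and }u\neq0 .
\end{equation}
The proof is the usual slope argument for isocrystals. For $u\neq0$, let $X^lu=\sum_{i<l}X^iu\,e_i$ be the first linear relation among $u,Xu,\dots$, and put $r_u=\max_i v(e_i)/(l-i)$. Give the span of these vectors the equivalent norm for which the $X^iu$, $i<l$, are orthogonal of norm $ir_u$. Then $N_j=\|X^ju\|-jr_u$ is $\le0$ for all $j\geq0$, and it is $0$ for $j<l$. It vanishes for infinitely many $j$. Indeed, suppose that $j$ is its last zero, and let $i$ be the least index attaining the maximum $r_u$. In the relation multiplied by $X^{j-i}$, the term $X^ju\,e_i$ would be strictly larger than all the others.

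Let $r$ be the largest $r_u$ for $u$ in our basis. Choose $N\geq1$ and $\varpi\in E$ with $v(\varpi)=-Nr$, and put $\phi(u)=X^Nu\varpi$. The powers of $\phi$ are uniformly bounded, and they do not tend to zero pointwise. So the semilinear map $\phi$ sends some lattice $L$ over the valuation ring into itself. Apply Fitting's lemma to the finite length quotients of $L$ and use completeness. This gives $L=L_0\oplus L_1$, where $\phi^j\to0$ on $L_0$ and $\phi L_1=L_1$. The subspace $L_0\hat E=\{u:\phi^ju\to0\}$ is proper. It is $A$-stable, because monomials commute up to scalars. So $L_0=0$ and $\phi L=L$, which proves \eqref{iso}.

Apply \eqref{iso} to the monomials of a basis of $\Lambda\oplus\Lambda$, and let $\nu$ be the linear function taking the resulting values $r$. Replace the norm by the equivalent norm $\sup_X(\|Xu\|-\nu(X))$, where $X$ runs over all monomials. It still has discrete values, and now $\|Xu\|=\nu(X)+\|u\|$ exactly.

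The associated graded space $\operatorname{gr}U$ is therefore a left $A$-module. It is also a finitely generated right module over the Noetherian ring $\operatorname{gr}\hat E$. Its $A$-torsion submodule is then finitely generated on the right, so it has a nonzero annihilator in $A$. Since $A$ is simple, this submodule is zero. Hence $\|fu\|=\nu(f)+\|u\|$ for all $f\in A$, and so for all $f\in F$. Now $eu_0=u_0e$ gives $\nu(e)=v(e)$.
\end{proof}

\subsection{The modular group}\label{S52}
Call a valuation \emph{degenerate} if $\HH$ has a bounded subspace of infinite dimension.

\begin{lemma}\label{deg}
$(1)$ If $(\xi,\eta)$ is degenerate, then $\xi$ and $\eta$ are linearly dependent.

$(2)$ For $\nu=(0,\eta)$, a subset of $\HH$ is bounded if and only if it lies in a finitely generated left $($equivalently, right$)$ $B$-submodule. In particular, $\nu$ is degenerate.
\end{lemma}
\begin{proof}
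$(1)$ Let $\xi,\eta$ be independent. Since $V$ is absolutely irreducible, $W\nu$ spans $V\oplus V$, and its elements sum to zero. So there is $c>0$ with
\[
\max_w\big((\lambda,w\xi)+(\mu,w\eta)\big)\geq c\,(|\lambda|+|\mu|)\qquad\text{for all }\lambda,\mu .
\]
Let $\|h\|_\nu\le N$, and let $g$ have maximal length in the support of $h$. By \eqref{lead}, $f_g=fc_g$ with $f\in B$. The function $c_g$ has degree zero for every $\deg_{w\xi}$. So \eqref{gauge} gives $c\,(|\lambda|+|g(0)|)\le N$ for each monomial $x^\lambda$ of $f$. Thus $g$ lies in a finite set and $f$ lies in a finite-dimensional space. Filtering by length, we see that the space of such $h$ is finite-dimensional.

$(2)$ By \eqref{gauge}, a set is bounded exactly when the supports of its elements lie in a fixed finite subset of $G$. Now use \eqref{PBW}.
\end{proof}

A degenerate valuation $(\xi,\eta)$ thus has a \emph{slope} $\eta/\xi\in\mathbb P^1(\Q)$. The group $\Out(\HH)$ acts on degenerate valuations by pull-back.

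\begin{proposition}\label{slope}
$(1)$ Every degenerate valuation is moved to one of the form $(0,\eta)$ by an element of $\SL_2(\Z)$.

$(2)$ If $\gamma\in\SL_2(\Z)$ moves $(0,\rho)$ to a valuation of slope $\infty$, then $\gamma=\pm\tau^j$ for some $j$.
\end{proposition}
\begin{proof}
We have $\tau^*(\xi,\eta)=(\xi,\xi+\eta)$, so $\tau$ adds $1$ to the slope. Let $\varphi^*(\xi,\eta)=(\xi',\eta')$, and let $\mu$ be dominant. All coefficients of $T_{y^\mu}$ have degree $\le0$ for every $\deg_{w\xi}$, and the leading one has degree $0$. Also $g(0)$ lies in the convex hull of $W\mu$ when $g\le y^\mu$. Therefore $\|Y_\mu\|_{(\xi,\eta)}=\max_w(\mu,w\eta)$.

Compare the gauges of $x^{-j\mu}$ and $\varphi(x^{-j\mu})=Y_{j\mu}$ as $j\to\infty$. We get $\max_w(\mu,-w\xi')=\max_w(\mu,w\eta)$ for all dominant $\mu$, so $|\xi'|=|\eta|$. Apply this again to $(\xi',\eta')$. Since $\varphi^2=\varsigma$ in $\Out(\HH)$, we get $|\eta'|=|\xi|$. So $\varphi$ takes a degenerate valuation of slope $s$ to one of slope $\pm1/s$. Now $(1)$ follows from the Euclidean algorithm.

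For $(2)$, note that $\tau$ and $\varsigma$ fix $(0,\rho)$. So the slope of $\gamma^*(0,\rho)$ is a function $\Theta(s)$ of the slope $s$ of the row vector $(0,1)\gamma$. It satisfies
\[
\Theta(\infty)=\infty,\qquad\Theta(s+1)=\Theta(s)+1,\qquad|\Theta(-1/s)|=1/|\Theta(s)| .
\]
We show by induction on the denominator that $\Theta(s)=s$. This is clear for integers. If $0<s<1$, then $-1/s$ and $-1/(s-1)$ have smaller denominators. So $|\Theta(s)|=s$ and $|\Theta(s)-1|=1-s$, whence $\Theta(s)=s$. In particular, $\Theta(s)=\infty$ only for $s=\infty$.
\end{proof}

\subsection{Localizing an invertible bimodule}\label{S53}
Let $M$ be an invertible $\HH'$-$\HH$-bimodule with inverse $M^*$.

\begin{proposition}\label{loc}
After twisting the right action by an element of $\SL_2(\Z)$, there are an isomorphism $\sigma:\D'\to\D$ with $\sigma(K')=K$ and embeddings $M,M^*\subset\D$ such that $\HH'$ acts through $\sigma$ and
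\begin{equation}\label{ctx}
MM^*=\sigma(\HH'),\qquad M^*M=\HH,\qquad MK=KM^*=\D .
\end{equation}
\end{proposition}
\begin{proof}
The ring $\End_\HH(M\oplus\HH)=\left(\begin{smallmatrix}\HH'&M\\M^*&\HH\end{smallmatrix}\right)$ is an order in a simple Artinian ring whose diagonal corners are $Q'$ and $Q$ (see \cite[Ch.~3]{MR}). We compute in this ring. It identifies $E'$ with $E$ up to an inner automorphism. Hence the valuation $(0,\rho')$ of $E'$ gives a valuation $v$ of $E$, and a gauge on the whole ring.

Write $1_{\HH'}=\sum m_im_i^*$ with $m_i\in M$ and $m_i^*\in M^*$. The map $h'\mapsto(m_i^*h'm_j)$ from $\HH'$ to matrices over $\HH$ is injective, and it takes bounded sets to bounded sets. So $v$ is degenerate. By Propositions~\ref{val} and~\ref{slope}, after twisting we have $v=(0,\eta)$.

Both $B'$ and $B$ are now bounded, and therefore so is $B'pB$ for each $p\in M$. The map $p\mapsto(m_i^*p)$ embeds $B'pB$, as a right $B$-module, in a bounded subset of some $\HH^N$. By Lemma~\ref{deg}(2), $B'pB$ is a finitely generated right $B$-module. By symmetry, it is also a finitely generated left $B'$-module.

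Nonzero elements of $B'$ act injectively, hence bijectively, on the finite-dimensional $K$-space $B'pK$. Together with the symmetric statement, this gives $K'M=MK$. Call this space $M_K$. The same holds for $M^*$, so $M_K$ is an invertible $\D'$-$\D$-bimodule. It is a union of $K'$-$K$-subbimodules which are finite-dimensional on both sides.

Let $\Omega$ be an algebraic closure of $K$. For a $\C$-embedding $\iota:K\to\Omega$, put $L(\iota)=\D\otimes_{K,\iota}\Omega$. Its weights for $K$ are the embeddings $\iota g$, $g\in G$, each with multiplicity one. So it is a simple $\D$-$\Omega$-bimodule, and it is the only one having the weight $\iota$. Let $\iota_0$ be the inclusion. Then
\[
M_K\otimes_\D L(\iota_0)=M_K\otimes_K\Omega
\]
is a simple $\D'$-$\Omega$-bimodule. By local finiteness it has a weight $\iota':K'\to\Omega$, and $\Omega$ is algebraic over $\iota'K'$. So it is isomorphic to $L'(\iota')$.

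Let $\mathcal G$ be the group of $\C$-automorphisms of $\Omega$ which preserve the isomorphism class of $L(\iota_0)$. It consists of those which restrict to an element of $G$ on $K$. The Morita equivalence commutes with twisting by automorphisms of $\Omega$. So $\mathcal G$ also consists of those which restrict to an element of $G'$ on $\iota'K'$. Thus $\mathcal G$ maps onto $G$ and onto $G'$, with kernels $\Gal(\Omega/K)$ and $\Gal(\Omega/\iota'K')$.

The image of the first kernel in $G'$ is normal. It is finite, since $K'$ is a finitely generated field. A finite normal subgroup of $G'$ commutes with all translations, so it is trivial. Hence $\iota'K'\subset K$, and by symmetry $\iota'K'=K$.

The weight $\iota'$ is thus defined over $K$, so there is $0\neq p_0\in M_K$ with $fp_0=p_0\,\iota'(f)$ for $f\in K'$. The map $\D'\to M_K$, $h\mapsto hp_0$, is bijective, because it becomes so after tensoring with $\Omega$. Since $\D$ is the endomorphism ring of the left $\D'$-module $M_K$, the rule $hp_0=p_0\,\sigma(h)$ defines an isomorphism $\sigma:\D'\to\D$ extending $\iota'$. Now identify $M$ with $p_0^{-1}M$ and $M^*$ with $M^*p_0$.
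\end{proof}

\subsection{Proof of Theorem~\ref{Main}}
Take $\sigma$ as in Proposition~\ref{loc}. We may compose it with a standard isomorphism on the side of $\HH'$, provided this extends to $\D'$; all those used below do. We may also conjugate it by an element of $K^*G$, which amounts to changing $p_0$. We will reduce $\sigma$ to the identity by these operations. At every stage, \eqref{ctx} provides $0\neq b\in B\cap M\cap M^*$, and then
\begin{equation}\label{comm}
b\,\sigma(\HH')\,b\subset\HH,\qquad b\,\HH\,b\subset\sigma(\HH').
\end{equation}

We need one family of test elements. Given an affine root $a$, write $a=ga_i$ and put $h_a=\psi_gT_i\psi_{g^{-1}}\in\HH$. Then
\begin{equation}\label{ha}
h_a=u+u's_a,\qquad u=n_g\,\frac{t_a-1}{1-x^a},\qquad u+u'=h_a(1)\in B .
\end{equation}
By \eqref{cop}, $u$ has a pole along every component of $x^a=1$.

\medskip\noindent\emph{Step 1: the action on $K$.}
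The normalizer of $K$ in $\D^*$ is $K^*G$, so $\sigma$ induces an isomorphism $G'\cong G$. This takes translations to translations, as they are the elements with finitely many conjugates. The joint eigenvectors of the translations in $K$ are the multiples of the $x^\lambda$. Hence
\[
\sigma(x^\lambda)=\chi(\lambda)\,x^{\theta_1\lambda},\qquad\sigma(y^\mu)\in K^*y^{\theta_2\mu},
\]
where $\chi$ is a character and $\theta_1,\theta_2:\Lambda'\to\Lambda$ are isomorphisms intertwining the same isomorphism $W'\cong W$. By Schur's lemma, $\theta_2=\pm\theta_1$ and $\theta_1$ is a similitude. It takes reflections to reflections, and $(1-s_\alpha)\Lambda=\Z\alpha$. So it takes $R'$ onto $R$, and it is an isometry. The commutation relations give $q'^{1/m}=q^{\pm1/m}$, with the same sign.

Use \eqref{inv1} if the sign is negative, then conjugate by an element of $W$ and apply an isomorphism of based root systems. We obtain $R'=R$, $q'=q$ and $\theta_1=\theta_2=1$. In particular, $\D'=\D$ and $\co\circ\,\sigma=\sigma\circ\co$.

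By \eqref{comm}, $b^2\co(h_a)\in\sigma(\co\HH')$. For all but finitely many $a$, the left side has a pole along $x^a=1$. Functions in $\sigma(\co\HH')$ have poles only along the hypersurfaces $\sigma(x^{a'})=1$. Therefore $\chi(\alpha)\in q_\alpha^\Z$ for every root $\alpha$. So there is $\mu\in\Lambda$ with $\chi(\alpha)=q^{(\alpha,\mu)}$ for all simple roots $\alpha$. Conjugating by a translation makes $\chi\in Z$, and a standard automorphism then makes $\chi=1$. Now $\sigma$ fixes $K$, and
\[
\sigma(g)=\beta(g)\,g,\qquad\beta(g)\in K^*,\qquad\beta(gg')=\beta(g)\,g(\beta(g')).
\]

\medskip\noindent\emph{Step 2: the parameter.}
Put $r(g)=\beta(g)\,c'_g/c_g$. Apply \eqref{lead} to $b\,\sigma(T'_g)\,b\in\HH$ and to $\sigma^{-1}(b\,T_g\,b)\in\HH'$. We find that
\begin{equation}\label{bdd}
b\,g(b)\,r(g)^{\pm1}\in B\qquad\text{for all }g\in G .
\end{equation}
So the number of zeros and poles of $r(g)$, counted with multiplicity, is bounded independently of $g$. Since $gI(g^{-1})=-I(g)$, the cocycle cancels from the product
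\[
r(g)\,g\big(r(g^{-1})\big)=\prod_{a\in I(g)}\frac{(1-t'_ax^a)(1-t'_ax^{-a})}{(1-t_ax^a)(1-t_ax^{-a})}\ .
\]
Take $g=y^{j\rho}$ with $j\to\infty$. For each $\alpha\in R$, the number of roots in $I(g)$ with gradient $\pm\alpha$ tends to infinity. Unless $t'_\alpha\in t_\alpha^{\pm1}q_\alpha^\Z$, none of the corresponding factors of the numerator is cancelled, which contradicts the bound. Using \eqref{inv2} for each root length as needed, we arrange that $t'=tq^k$. In particular, $t'$ satisfies \eqref{A2}.

\medskip\noindent\emph{Step 3: the cocycle.}
We now have
\[
c'_g/c_g=\prod_{a\in\Psi\setminus g\Psi}(1-t_ax^a)\Big/\prod_{a\in\Phi_+\setminus g\Phi_+}(1-t_ax^a),
\]
and $\Psi$ differs from $\Phi_+$ by a finite set. Together with \eqref{bdd}, this gives a finite set $S$ of prime divisors such that the divisor of $\beta(g)$ is supported on $S\cup gS$ for all $g$.

For a prime divisor $D$, choose $g$ with $g^{-1}D\notin S$, which is possible since the orbit is infinite. Put $\lambda_D=\ord_D\beta(g)$. The cocycle identity shows that $\lambda_D$ does not depend on $g$, that $\lambda_D=0$ for $D\notin S$, and that
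\[
\ord_D\beta(g)=\lambda_D-\lambda_{g^{-1}D}\qquad\text{for all }g\in G .
\]
Since $B$ is factorial, there is a function with divisor $\sum\lambda_DD$. After conjugating by it, we may assume that every $\beta(g)$ is a unit of $B$.

Next take the element $h_a=u+u's_a$ of \eqref{ha} for the algebra $\HH'$. By \eqref{comm}, $b\,\sigma(h_a)\,b$ maps $1$ into $B$. Since $u+u'\in B$, this says that
\[
b\,u\,\big(b-s_a(b)\,\beta(s_a)\big)\in B .
\]
The reflection $s_a$ fixes the hypersurface $x^a=1$ pointwise. So $\beta(s_a)=1$ on this hypersurface whenever $b$ vanishes on none of its components, that is, for all but finitely many $a$. The cocycle identity gives
\[
\beta(s_{ga})=g(\beta(s_a))\cdot\beta(g)/s_{ga}(\beta(g)),
\]
so this property is $G$-invariant. It therefore holds for all $a$. A unit of $B$ which equals $1$ on $x^a=1$ is a power of $x^a$. Thus $\beta(s_i)=(x^{a_i})^{j_i}$ with $j_i\in\Z$.

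Conjugating by a monomial $x^\lambda$, we make $j_1=\dots=j_n=0$. Composing with a power of $\tau$, we make $j_0=0$. Then $\beta$ is trivial on $W_{\rm aff}$, so its values are $W_{\rm aff}$-invariant, hence constant. So $\beta$ is a character of $\Pi$, and an element of $1\times Z$ removes it.

Now $\sigma$ is the identity, and Lemma~\ref{uniq} gives $M=\Sh_k$ and $M^*=\Sh_k^*$. Suppose finally that $\HH'=\HH$ from the start. Then the sign in Step~1 is positive by \eqref{A1}, and Step~2 needs no inversion. So only standard automorphisms were used, and $k=0$. \qed

\section{Appendix: Comparison with the Quantum Torus}

The entries for $A_q$ are taken from \cite{BRT}. Those for $\HH$ assume \eqref{A1} and \eqref{A2}, and compare algebras of the same type $R$.

\begin{center}
\renewcommand{\arraystretch}{1.4}
\begin{tabularx}{\linewidth}{|l|X|X|}
\hline
Property & Quantum torus $A_q$ & DAHA $\HH_{q,t}(R)$\\ \hline
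Picard group & $(\C^*/q^\Z)^2\rtimes\SL_2(\Z)$ & $Z^2\rtimes\big(\SL_2(\Z)\times\Sigma\big)/\langle(-1,\varsigma)\rangle$\\ \hline
Outer automorphisms & all of the Picard group & all of the Picard group\\ \hline
Isomorphism & $q'=q^{\pm1}$ & $q'^{1/m}=q^{\pm1/m}$ and $t'_\alpha=t_\alpha^{\pm1}$\\ \hline
Morita equivalence & the same as isomorphism & also the shifts $t\mapsto tq^k$ with $\Sh_k$ invertible; all shifts for generic parameters\\ \hline
\end{tabularx}
\end{center}

\end{document}
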